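\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}

\newcommand{\zo}{\{0,1\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\adeg}{\widetilde{\operatorname{deg}}}
\newcommand{\OR}{\mathsf{OR}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\SUM}{\mathsf{SUM}}

\title{Tight Bounds on the Approximate Degree of\\ Subquadratic-Size AC$^0$ Formulas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bun and Thaler proved that for every $\delta>0$, some $n$-variable function in AC$^0$ has approximate degree $\Omega(n^{1-\delta})$. Sherstov later obtained this bound for DNFs of constant width. Both constructions give formulas whose size is a polynomial with exponent growing as $\delta\to0$.

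We prove the same lower bound for formulas of size $O(n^{2-2\delta})$, which is the smallest size possible. More generally, for every $L\le n^{2-\delta}$ there is a monotone formula on $n$ variables of size at most $L$, depth $O(\log(1/\delta))$, and approximate degree $\Omega(\sqrt L)$. This matches, up to a constant factor, Reichardt's upper bound for formulas of any depth. The function is also a DNF of constant width, and it has a constant-depth circuit with $O(n)$ wires.

We then show that this theorem fails at the endpoint: constant-depth formulas of size $O(n^2)$ have approximate degree $o(n)$. We do not settle whether all of AC$^0$ has approximate degree $o(n)$. However, we prove that if some AC$^0$ function has linear approximate degree, then so does a constant-depth formula of size $O(n^{2+\delta})$.

Our construction also yields:
\begin{itemize}
\item Linear approximate degree for circuits with $O(n)$ wires and depth $O(\log\log n)$. This depth is optimal.
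\item An $\Omega(\sqrt L)$ quantum communication lower bound for constant-depth formulas of size $L\le n^{2-\delta}$.
\item A lower bound of $n^{1-O(K^{-1/9})}$ on the approximate degree of the $K$-sum function.
\end{itemize}
\end{abstract}

\section{Introduction}

For a function $f\colon\zo^n\to\zo$, let $\adeg_\eps(f)$ be the minimum degree of a real polynomial $p$ with $|p(x)-f(x)|\le\eps$ for all $x\in\zo^n$. The \emph{approximate degree} of $f$ is $\adeg(f):=\adeg_{1/3}(f)$, and it never exceeds $n$. Lower bounds on this quantity transfer to quantum query complexity~\cite{beals} and to communication complexity~\cite{patmat}. These transfers are most informative when $f$ is easy to compute, which has drawn attention to the class AC$^0$ of polynomial-size, constant-depth circuits. The central question, highlighted by Bun and Thaler~\cite{bt}, is the following.

\begin{problem}\label{prob:linear}
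Does some function in $\operatorname{AC}^0$ have approximate degree $\Omega(n)$?
\end{problem}

Bun and Thaler came within a factor of $n^\delta$ of a positive answer, for every constant $\delta>0$. In this paper we determine how small a formula achieving their bound can be. A formula with $L$ leaves has approximate degree $O(\sqrt L)$~\cite{reichardt}, so approximate degree $\Omega(n^{1-\delta})$ requires $\Omega(n^{2-2\delta})$ leaves. We show that this many leaves suffice, in constant depth and with no logarithmic loss. We also show that the corresponding statement for $\delta=0$ is false.

\medskip\noindent\textbf{Applications.}
Section~\ref{sec:apps} derives three further results from the construction.
\begin{itemize}
\item Among circuits with $O(n)$ wires, the least depth that permits approximate degree $\Omega(n)$ is $\Theta(\log\log n)$.
\item The $\Omega(n^{1-\delta})$ quantum communication lower bound of~\cite{bt} holds for formulas of size $O(n^{2-2\delta})$.
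\item The exponent in the approximate degree of $K$-sum tends to $1$ as $K$ grows. This function was proposed as a hard candidate in~\cite[Section 6]{bt}.
\end{itemize}

\subsection{Prior Work on Approximate Degree}

\subsubsection{Lower Bounds for Constant Depth}
Nisan and Szegedy~\cite{ns} showed that $\adeg(\OR_n)=\Theta(\sqrt n)$, and Aaronson and Shi~\cite{as} reached the exponent $2/3$ with Element Distinctness. Bun and Thaler~\cite{bt} obtained $\Omega(n^{1-\delta})$ in depth $O(\log(1/\delta))$. They iterate a transformation that raises the approximate degree from $d$ to about $n^{1/3}d^{2/3}$. Sherstov and Wu~\cite{sw} extended their bound to threshold degree. Sherstov~\cite{dnf} proved it for DNFs of constant width, which is optimal in depth.

These constructions are far from optimal in formula size. Each round of the transformation in~\cite{bt} replaces every leaf by a subformula with at least $n$ leaves. The DNFs of~\cite{dnf} have size $n^{C}$, where $C$ depends on $\delta$.

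\subsubsection{Bounds in Terms of Size}
Reichardt's $O(\sqrt L)$ bound is attained by $\OR_n$ when $L=n$. It is attained by parity when $L=\Theta(n^2)$, but parity is not in AC$^0$. Childs, Kimmel, and Kothari~\cite{ckk} studied the sizes in between for \emph{quantum query complexity}, and showed that depth three is nearly as hard as unbounded depth. Quantum lower bounds do not imply approximate degree lower bounds. For example, Surjectivity needs nearly linearly many quantum queries but has approximate degree $\tilde\Theta(n^{3/4})$~\cite{bkt18,algopoly}.

Bun, Kothari, and Thaler~\cite{bkt19} proved that circuits of depth $\ell$ with $O(n)$ gates have approximate degree $\tilde O(n^{1-2^{-\ell}})$. This answers Problem~\ref{prob:linear} in the negative for linear size. Their bound is trivial for circuits with $n^2$ gates and depth at least two.

\subsection{Our Results and Techniques}

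The \emph{size} of a formula is its number of leaves. Our main lower bound is as follows.

\begin{theorem}\label{thm:lower}
Fix $0<\delta\le1/2$. For all $n$ and all $1\le L\le n^{2-\delta}$, there is a monotone formula on $n$ variables, of size at most $L$ and depth $O(\log(1/\delta))$, that computes a function of approximate degree $\Omega_\delta(\sqrt L)$. The same function has a monotone DNF of width $(1/\delta)^{O(1)}$, and a monotone circuit of depth $O(\log(1/\delta))$ with $O(n)$ wires.
\end{theorem}

Taking $L=n^{2-\delta}$ recovers the degree bounds of~\cite{bt} and~\cite{dnf}. One difference is that those constructions are explicit, while ours uses expander graphs chosen at random.

It is natural to hope that Theorem~\ref{thm:lower} holds all the way to $L=\Theta(n^2)$, which would solve Problem~\ref{prob:linear}. We prove that it does not.

\begin{theorem}\label{thm:upper}
Every family of constant-depth formulas on $n$ variables with $O(n^2)$ gates has approximate degree $o(n)$. In particular, this holds for constant-depth formulas of size $O(n^2)$.
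\end{theorem}

Thus, for a constant $\alpha\in[1,2]$, constant-depth formulas of size $O(n^\alpha)$ can have approximate degree $\Omega(n^{\alpha/2})$ if and only if $\alpha<2$. Our third theorem shows that any improvement to the exponent $2$ in Theorem~\ref{thm:upper} would answer Problem~\ref{prob:linear} in the negative.

\begin{theorem}\label{thm:magnify}
Suppose that some function in $\operatorname{AC}^0$ has approximate degree $\Omega(n)$. Then for every $\delta>0$, some family of constant-depth formulas of size $O(n^{2+\delta})$ has approximate degree $\Omega(n)$.
\end{theorem}

Following the plan of~\cite{bt}, we obtain Theorem~\ref{thm:lower} by iterating a hardness amplification theorem. Ours multiplies the formula size by $O(B)$ and the approximate degree by $\Omega(\sqrt B)$, while the number of variables grows by only a constant factor.

\begin{theorem}\label{thm:amp}
There is an absolute constant $c>0$ with the following property. Let $f\colon\zo^N\to\zo$ have $\adeg(f)=d\ge1$, and let $B$ be an integer with $1\le B\le(N/d)^{2/5}$. Then there are functions $Y_1,\dots,Y_N\colon\zo^{22N}\to\zo$ such that $g=f(Y_1,\dots,Y_N)$ satisfies
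\[\adeg(g)\ge c\cdot d\sqrt B.\]
Moreover:
\begin{itemize}
\item Each $Y_i$ has a monotone formula of depth $3$ and size at most $192B$.
\item Each $Y_i$ has a monotone DNF of width $6$.
\item A single monotone circuit of depth $3$ with $O(N)$ wires computes all of $Y_1,\dots,Y_N$.
\end{itemize}
\end{theorem}

\subsubsection{Hardness Amplification}
Replacing each input of $f$ by an $\OR$ of $B$ new variables has the right effect on size and on degree, but it needs $NB$ variables. To save variables, we encrypt the input of $f$ with a key of only $O(N/B)$ bits. Each input bit is masked by the parity of five key bits, and only the key bits are replaced by $\OR$ gates.

The analysis has two steps. First, a bounded polynomial of degree $t$ behaves like a polynomial of degree $O(t/\sqrt B)$ in the key. Second, the masks are chosen according to an expander, so unmasking $s$ inputs of $f$ takes at least $s$ key bits. An approximation to $g$ therefore yields an approximation to $f$ of degree $O(t/\sqrt B)$. No dual polynomials are needed.

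The first step adapts the dilation and squarefree extraction arguments that Pednekar and Podder~\cite{pp} used to prove their composition theorem. The masks are the expander-based hash functions of Siegel~\cite{siegel}.

\subsubsection{Sparsification at Quadratic Size}
In a formula of constant depth, most leaves lie in a small subformula whose parent is far larger. The small children of each such parent form a DNF or CNF of bounded width. We show that, for an additive cost of $\eps n$ in degree, any number of bounded-width DNFs can be reduced simultaneously to constant average size. This shrinks the formula by a large constant factor, and Reichardt's bound then gives Theorem~\ref{thm:upper}. The statement is in the spirit of the sparsification lemma for a single CNF~\cite{ipz} and of the pruning algorithm in~\cite{ckk}.

\subsection{Paper Organization}
Section~\ref{sec:prelims} lists the known results that we use. Section~\ref{sec:lower} proves Theorems~\ref{thm:lower} and~\ref{thm:amp}, and Section~\ref{sec:quadratic} proves Theorems~\ref{thm:upper} and~\ref{thm:magnify}. The applications appear in Section~\ref{sec:apps}, followed by open questions in Section~\ref{sec:future}.

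\section{Preliminaries}\label{sec:prelims}

Circuits and formulas consist of $\AND$ and $\OR$ gates of unbounded fan-in, with negations only at the inputs. A function on $n$ variables need not depend on all of them. A \emph{term} is a conjunction of literals on distinct variables, and we identify it with its set of literals. A $w$-DNF is a disjunction of terms with at most $w$ literals each. The empty term equals $1$ and the empty DNF equals $0$. Polynomials on the Boolean cube are taken to be multilinear.

\begin{fact}[Standard error reduction]\label{fact:error}
There is an absolute constant $C_0$ such that every Boolean function $f$ is approximated to error $1/20$ by a polynomial of degree at most $C_0\cdot\adeg(f)$ whose values on the cube lie in $[0,1]$.
\end{fact}

\begin{fact}[Reichardt~\cite{reichardt}, with~\cite{beals}]\label{fact:reichardt}
A function computed by a formula of size $L$ has approximate degree $O(\sqrt L)$.
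\end{fact}

\begin{fact}[Sherstov {\cite[Theorem 5.1]{algopoly}}]\label{fact:cnf}
If $f$ is a $w$-CNF on $n$ variables and $\Delta\ge2$, then
\[\adeg_{2^{-\Delta}}(f)=O_w\bigl(n^{w/(w+1)}\Delta^{1/(w+1)}\bigr).\]
\end{fact}

\begin{fact}[V.~A.~Markov; see~\cite{rivlin}]\label{fact:markov}
Let $q$ be a univariate real polynomial of degree at most $t$ with $|q|\le1$ on $[0,1]$. For $r\ge1$, the coefficient of $s^r$ in $q(s)$ has absolute value at most
\[\frac{2^r\,t^{2r}}{r!\,(2r-1)!!}=\frac{(2t)^{2r}}{(2r)!}\le\left(\frac{et}{r}\right)^{2r}.\]
\end{fact}

\noindent\textbf{Masking.}
Write $\chi_I(u)=(-1)^{\sum_{i\in I}u_i}$. For a matrix $A\in\F_2^{N\times M}$ and a set of rows $I\subseteq[N]$, let $\partial_AI\subseteq[M]$ be the support of the sum of those rows. Then $\chi_I(A\kappa)=\chi_{\partial_AI}(\kappa)$ for every $\kappa\in\zo^M$.

\begin{lemma}\label{lem:mask}
Let $f\colon\zo^N\to\zo$ be nonconstant, and let $A\in\F_2^{N\times M}$. Suppose that
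\[Q(u,\kappa)=\sum_{I\subseteq[N],\,S\subseteq[M]}\hat Q(I,S)\,\chi_I(u)\,\chi_S(\kappa)\]
approximates $f(u\oplus A\kappa)$ to error $1/3$. Then $\hat Q(I,\partial_AI)\ne0$ for some $I$ with $|I|\ge\adeg(f)$.
\end{lemma}

\begin{proof}
Averaging over a uniformly random $\kappa$ gives
\[\E_\kappa\,Q(y\oplus A\kappa,\kappa)=\sum_I\hat Q(I,\partial_AI)\,\chi_I(y).\]
The left side is within $1/3$ of $f(y)$ for every $y$. So the right side has degree at least $\adeg(f)$.
\end{proof}

\section{Amplifying Approximate Degree at Optimal Cost in Size}\label{sec:lower}

We first iterate Theorem~\ref{thm:amp} and deduce Theorem~\ref{thm:lower}. The rest of the section proves Theorem~\ref{thm:amp}. Throughout the paper, $\beta_k:=(4/5)^k$.

\begin{theorem}\label{thm:general}
There are absolute constants $a,C$ such that the following holds for all integers $k\ge0$ and $m\ge1$. There is a function $f_k$ on $N_k=22^km$ variables with
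\[\adeg(f_k)\ge\frac{N_k}{a\cdot m^{\beta_k/2}}.\]
It has a monotone formula of depth $3k+1$ and size at most $C^km^{2-\beta_k}$, a monotone DNF of width $6^k$, and a monotone circuit of depth $3k+1$ with at most $CN_k$ wires.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general} assuming Theorem~\ref{thm:amp}]
Let $f_0=\OR_m$. Given a nonconstant $f_j$, put $\rho_j=N_j/\adeg(f_j)\ge1$. Let $f_{j+1}$ be the function that Theorem~\ref{thm:amp} produces from $f_j$ with $B_j=\lfloor\rho_j^{2/5}\rfloor$. It is again nonconstant. Since $B_j\ge\rho_j^{2/5}/2$,
\[\rho_{j+1}\le\frac{22\rho_j}{c\sqrt{B_j}}\le\frac{32}{c}\cdot\rho_j^{4/5}.\]
By~\cite{ns}, we can choose an absolute constant $a\ge(32/c)^5$ with $\rho_0\le a\sqrt m$. Induction gives $\rho_j\le a\,m^{\beta_j/2}$ for all $j$, which is the claimed degree bound.

Because $\sum_{j<k}\beta_j/5=1-\beta_k$, the size of the formula is at most
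\[m\prod_{j<k}192B_j\le m\prod_{j<k}192\,a^{2/5}m^{\beta_j/5}=(192\,a^{2/5})^k\,m^{2-\beta_k}.\]
Each round adds $3$ to the depth and multiplies the DNF width by $6$. The number of wires is $m+\sum_{j<k}O(N_j)=O(N_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $k=O(\log(1/\delta))$ be the least integer with $\beta_k\le\delta$. We may assume that $C\ge22^2$. If $L<C^k$, a single variable suffices. Otherwise apply Theorem~\ref{thm:general} with $m=\lfloor(L/C^k)^{1/(2-\beta_k)}\rfloor\ge1$. The formula has size at most $L$, and the number of variables is $22^km\le L^{1/(2-\beta_k)}\le n$. The approximate degree is at least
\[\frac{m^{1-\beta_k/2}}{a}\ge\frac{1}{2a}\sqrt{L/C^k}=\Omega_\delta(\sqrt L).\qedhere\]
\end{proof}

\subsection{Step 1: Polynomials Behind a Layer of OR Gates}

Consider $mB$ Boolean variables arranged in $m$ blocks of size $B$. For $v\in\zo^m$, let $\mathcal D_v$ be the following distribution, in which the blocks are independent. Block $j$ is zero if $v_j=0$, and is a uniformly random string of Hamming weight one if $v_j=1$. In particular, the $\OR$ of block $j$ always equals $v_j$.

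\begin{lemma}[cf.~\cite{pp}]\label{lem:or}
Let $p\colon\zo^{mB}\to[0,1]$ have degree at most $t$. Let $P_r$ be the homogeneous part of degree $r$ of the multilinear polynomial $P(v)=\E_{x\sim\mathcal D_v}\,p(x)$. Then for all $r\ge1$ and $v\in\zo^m$,
\[|P_r(v)|\le\left(\frac{41\,t^2}{r^2B}\right)^r.\]
\end{lemma}

\begin{proof}
Let $R(y_1,\dots,y_m)$ be the polynomial obtained from $p$ by substituting $y_j$ for every variable in block $j$. We do not multilinearize $R$. Since $p$ is multilinear, $R$ maps $[0,1]^m$ into $[0,1]$. Let $R_r$ be the homogeneous part of $R$ of degree $r$. Then $R_r(y)$ is the coefficient of $s^r$ in $R(sy)$, so Fact~\ref{fact:markov} gives
\begin{equation}\label{eq:hom}
|R_r(y)|\le(et/r)^{2r}\qquad\text{for all }y\in[0,1]^m.
\end{equation}

A monomial of $p$ with two variables in the same block vanishes under $\mathcal D_v$. A monomial with one variable in each block of a set $S$, and no other variables, has expectation $B^{-|S|}\prod_{j\in S}v_j$. Hence $P_r=B^{-r}R^*_r$, where $R_r^*$ consists of the squarefree monomials of $R_r$.

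To bound $R_r^*$, give each $j\in[m]$ an independent, uniformly random color in $[r]$. For $J\subseteq[r]$, obtain $v^J$ from $v$ by zeroing the coordinates whose color is not in $J$. By inclusion-exclusion,
\begin{equation}\label{eq:ie}
\sum_{J\subseteq[r]}(-1)^{r-|J|}R_r(v^J)
\end{equation}
is the value at $v$ of those monomials of $R_r$ whose variables use all $r$ colors. Such a monomial is squarefree. Conversely, each squarefree monomial of degree $r$ uses all the colors with probability $r!/r^r\ge e^{-r}$. So the expectation of~\eqref{eq:ie} is $(r!/r^r)R_r^*(v)$, and~\eqref{eq:hom} gives
\[|R_r^*(v)|\le e^r\cdot2^r\cdot(et/r)^{2r}.\]
The lemma follows because $2e^3<41$.
\end{proof}

\subsection{Step 2: Choosing the Masks}

Maps $\Gamma_1,\dots,\Gamma_5\colon[N]\to[M]$ define a matrix $A$ over $\F_2$ with rows indexed by $[N]$ and columns indexed by $[5]\times[M]$. Row $i$ has its ones in the five columns $(l,\Gamma_l(i))$. The next lemma is the usual unique-neighbor property of random bipartite graphs.

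\begin{lemma}\label{lem:expander}
For all $N,M\ge1$, the maps can be chosen so that $|\partial_AI|\ge|I|$ whenever $|I|\le M^2/(200N)$.
\end{lemma}

\begin{proof}
Choose the maps uniformly at random, and fix a set $I$ of size $s\ge1$. Reveal the $5s$ pairs $(l,\Gamma_l(i))$ with $i\in I$ one at a time. Given the past, each pair repeats an earlier one with probability at most $s/M$. If there are at most $2s$ repeats, then at least $3s$ distinct pairs occur. In that case at least $2\cdot3s-5s=s$ pairs occur exactly once, and they all belong to $\partial_AI$. The probability that some set of size $s$ fails is therefore at most
\[\binom Ns\,2^{5s}\left(\frac sM\right)^{2s}\le\left(\frac{32eNs}{M^2}\right)^s\le0.44^s.\]
These bounds sum to less than $1$.
\end{proof}

\subsection{Step 3: Completing the Proof}\label{sec:construction}

\begin{proof}[Proof of Theorem~\ref{thm:amp}]
Let $M=\lceil N/B\rceil$, and take $\Gamma_1,\dots,\Gamma_5$ and $A$ from Lemma~\ref{lem:expander}. The hypothesis $B^{5/2}\le N/d$ gives
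\begin{equation}\label{eq:room}
\frac{M^2}{200N}\ge\frac{N}{200B^2}\ge\frac{d\sqrt B}{200}.
\end{equation}

\paragraph{The construction.}
For each $i\in[N]$ we introduce two variables $z_{i,0}$ and $z_{i,1}$. For each $(l,j,b)\in[5]\times[M]\times\zo$ we introduce a block of $B$ variables, and we write $X_{l,j,b}$ for the $\OR$ of this block. Since $MB\le2N$, there are at most $22N$ variables, and we add unused ones to reach exactly $22N$. Define
\begin{equation}\label{eq:Y}
Y_i=\bigvee_{b_0\oplus b_1\oplus\dots\oplus b_5=1}\Bigl(z_{i,b_0}\wedge\bigwedge_{l=1}^5X_{l,\Gamma_l(i),b_l}\Bigr).
\end{equation}
This is a monotone formula of depth $3$ and size $32(1+5B)\le192B$. Expanding it gives a monotone DNF of width $6$. If the gates $X_{l,j,b}$ are shared, then all of the $Y_i$ together use $10MB+O(N)=O(N)$ wires.

\paragraph{The lower bound.}
Let $p$ be the polynomial that Fact~\ref{fact:error} provides for $g$, with the unused variables set to $0$. Let $t$ be its degree. We show that $t>d\sqrt B/200$, which proves the theorem with $c=1/(200C_0)$. Suppose instead that $t\le d\sqrt B/200$.

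For $u\in\zo^N$, substitute $z_{i,1}=u_i$ and $z_{i,0}=1-u_i$ into $p$. Apply Lemma~\ref{lem:or} to the resulting polynomial in the $10M$ blocks. This defines $P(u,v)=\sum_rP_r(u,v)$, where $P_r$ is homogeneous of degree $r$ in $v$. The coefficients of $P_r(u,\cdot)$ are linear combinations of the coefficients of the restricted polynomial, so they have degree at most $t$ in $u$. The lemma gives
\begin{equation}\label{eq:tail}
\sum_{r\ge d}|P_r(u,v)|\le\sum_{r\ge1}\left(\frac{41}{200^2}\right)^r<\frac1{20}.
\end{equation}

For a key $\kappa\in\zo^{[5]\times[M]}$, define $v(\kappa)$ by $v_{l,j,1}=\kappa_{l,j}$ and $v_{l,j,0}=1-\kappa_{l,j}$. On the support of $\mathcal D_{v(\kappa)}$, Equation~\eqref{eq:Y} evaluates to $Y_i=u_i\oplus(A\kappa)_i$. Hence $P(u,v(\kappa))$ is within $1/20$ of $f(u\oplus A\kappa)$. By~\eqref{eq:tail}, the truncation
\[Q(u,\kappa)=\sum_{r<d}P_r(u,v(\kappa))\]
is within $1/10$ of $f(u\oplus A\kappa)$. It has degree at most $t$ in $u$, and degree less than $d$ in $\kappa$.

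Lemma~\ref{lem:mask} now gives a set $I$ with $d\le|I|\le t$ and $|\partial_AI|<d$. By~\eqref{eq:room}, this contradicts Lemma~\ref{lem:expander}.
\end{proof}

\section{Analyzing Formulas of Quadratic Size}\label{sec:quadratic}

Theorem~\ref{thm:upper} rests on the following sparsification theorem. Note that $W$ does not depend on the number of DNFs, on their sizes, or on the function that combines them.

\begin{theorem}\label{thm:sparsify}
For every integer $w\ge1$ and every $\eps\in(0,1)$, there are constants $W=W(w,\eps)\ge1$ and $n_0$ such that the following holds for $n\ge n_0$. Let
\[F(x)=\Phi(x,g_1(x),\dots,g_m(x)),\]
where $g_1,\dots,g_m$ are $w$-DNFs on $n$ variables and $\Phi\colon\zo^{n+m}\to\zo$ is arbitrary. Then there are $w$-DNFs $g_1',\dots,g_m'$, with at most $Wm$ terms in total, such that $F'(x)=\Phi(x,g'_1(x),\dots,g'_m(x))$ satisfies
\[\adeg(F)\le\eps n+C_0\cdot\adeg(F').\]
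\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:upper} assuming Theorem~\ref{thm:sparsify}]
First consider a formula $F$ of constant depth $\ell$ and size $L=O(n^2)$. Fix $\eps\in(0,1)$, and define an increasing sequence of constants by
\[w_0=1,\qquad w_{j+1}=\bigl\lceil\ell\cdot w_j\cdot W(w_j,\eps)/\eps^2\bigr\rceil.\]
The \emph{weight} of a node is the number of leaves in its subformula. Each leaf lies below at most $\ell$ gates. By averaging, there is a $j<\lceil\ell/\eps^2\rceil$ such that at most $\eps^2L$ leaves lie below a gate with weight in $(w_j,w_{j+1}]$. Call a node \emph{light} if its weight is at most $w_j$, \emph{heavy} if its weight exceeds $w_{j+1}$, and \emph{medium} otherwise. We may assume that the root is heavy, since otherwise $F$ has constant size.

Gates at the same distance from the root have disjoint sets of leaves. So the number $m$ of heavy gates is at most $\ell L/w_{j+1}$. Each light node depends on at most $w_j$ variables. Thus the light children of a heavy $\OR$ gate combine into one $w_j$-DNF, and those of a heavy $\AND$ gate combine into the negation of one. Call these DNFs $g_1,\dots,g_m$. Every leaf that they do not absorb lies below a medium gate. Hence $F=\Phi(x,g_1,\dots,g_m)$, where $\Phi$ is a formula that reads each $g_i$ once and has at most $\eps^2L$ other leaves.

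Apply Theorem~\ref{thm:sparsify}. After constants are eliminated, $F'$ has a formula of size at most
\[\eps^2L+w_j\cdot W(w_j,\eps)\cdot m\le2\eps^2L.\]
By Fact~\ref{fact:reichardt}, $\adeg(F)\le\eps n+O(\eps\sqrt L)=O(\eps n)$ for all large $n$, where the implied constant does not depend on $\eps$. As $\eps$ was arbitrary, $\adeg(F)=o(n)$.

Now suppose only that $F$ has $O(n^2)$ gates. The literals that feed a given gate combine into a $1$-DNF or the negation of one. Applying Theorem~\ref{thm:sparsify} with $w=1$ gives a constant-depth formula $F'$ of size $O_\eps(n^2)$. By the first part, $\adeg(F)\le\eps n+o(n)$ for every fixed $\eps$.
\end{proof}

We prove Theorem~\ref{thm:sparsify} in three steps. Step 1 reads a small random set of variables, after which the input satisfies few terms. Step 2 splits the inputs that satisfy few terms into a small number of classes, on each of which only few terms can be satisfied at all. Step 3 combines the classes into a single polynomial.

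\subsection{Step 1: Reducing the Number of Satisfied Terms}

Let $\sigma=\eps/40$ and $s=20m\sigma^{-w}$. For $S\subseteq[n]$ and $\alpha\in\zo^S$, define the DNF $g_i^{S,\alpha}$ as follows. Substitute $\alpha$ into $g_i$, discard the falsified terms, and keep one copy of each inclusion-minimal term that remains. This DNF agrees with $g_i$ on every input that extends $\alpha$.

Let $\mathcal L_{S,\alpha}$ be the list of all terms of $g_1^{S,\alpha},\dots,g_m^{S,\alpha}$ in a fixed order. A term that occurs in several of these DNFs is listed once for each. Let $V_{S,\alpha}$ be the set of inputs that extend $\alpha$ and satisfy at most $s$ terms of the list.

The counting argument in the next proof is the one behind the spread lemma~\cite{alwz}, in the minimal-fragment form of Park and Pham~\cite{parkpham}.

\begin{lemma}\label{lem:fragments}
Let $S$ contain each element of $[n]$ independently with probability $\sigma$. Then for every $x\in\zo^n$, we have $x\in V_{S,x|_S}$ with probability at least $19/20$.
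\end{lemma}

\begin{proof}
Fix $i$, and let $\mathcal T$ be the family of variable sets of the terms of $g_i$ that $x$ satisfies. Any subset of a satisfied term is satisfied. So the terms of $g_i^{S,x|_S}$ that $x$ satisfies correspond to the minimal members of $\{T\setminus S:T\in\mathcal T\}$.

For each $Z\subseteq[n]$ that contains a member of $\mathcal T$, fix one such member $T_Z$. Suppose that $U$ is a minimal member of $\{T\setminus S:T\in\mathcal T\}$, and let $Z=S\cup U$. Then $T_Z$ is defined and $T_Z\setminus S\subseteq U$. Minimality forces equality, so $U\subseteq T_Z$. Also $S=Z\setminus U$. The expected number of minimal members is therefore at most
\[\sum_Z\sum_{U\subseteq T_Z}\Pr[S=Z\setminus U]=\sum_Z\Pr[S=Z]\sum_{U\subseteq T_Z}\left(\frac{1-\sigma}{\sigma}\right)^{|U|}\le\sigma^{-w}.\]
Sum over $i$ and apply Markov's inequality.
\end{proof}

\subsection{Step 2: Partitioning the Inputs}

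The next lemma combines the halving argument of online learning~\cite{littlestone} with the fingerprint counting of the container method~\cite{kw}. Let $H$ denote the binary entropy function.

\begin{lemma}\label{lem:classes}
Fix $S$, $\alpha$, and an integer $\lambda\ge2w$. Let $\theta=H(w/\lambda)+w/\lambda$. There is a family $\mathcal E_{S,\alpha}$ of at most $2^{\theta n}$ pairwise disjoint subsets of $\zo^n$ that covers $V_{S,\alpha}$ and has the following properties.
\begin{itemize}
\item Each $E\in\mathcal E_{S,\alpha}$ is the set of solutions of a $w$-CNF.
\item For each $E\in\mathcal E_{S,\alpha}$, all but at most $2^\lambda s$ terms of $\mathcal L_{S,\alpha}$ vanish identically on $E$.
\end{itemize}
\end{lemma}

\begin{proof}
Run the following process on an input $x\in V_{S,\alpha}$, starting from $V_0=V_{S,\alpha}$. Call a term of the list \emph{rare at time $j$} if at most $2^{-\lambda}|V_j|$ members of $V_j$ satisfy it. If $x$ satisfies no such term, stop. Otherwise let $T_{j+1}$ be the first such term that $x$ satisfies, and let $V_{j+1}$ consist of the members of $V_j$ that satisfy $T_{j+1}$.

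We always have $x\in V_j$ and $|V_j|\le2^{n-\lambda j}$. So the process stops at some time $t\le n/\lambda$. Call $\tau=(T_1,\dots,T_t)$ the \emph{transcript} of $x$. It determines $V_0,\dots,V_t$, and hence the rare terms at every time.

For each transcript $\tau$ that arises, let $E_\tau$ be the set of all $y\in\zo^n$ such that:
\begin{itemize}
\item for each $j<t$, the first term that is rare at time $j$ and satisfied by $y$ is $T_{j+1}$; and
\item $y$ satisfies no term that is rare at time $t$.
\end{itemize}
These conditions require certain terms to be true and others to be false, so they define a $w$-CNF. Each $x\in V_{S,\alpha}$ lies in the set of its own transcript. Two different transcripts impose contradictory conditions at the first time they differ, so the sets $E_\tau$ are disjoint.

A random member of $V_t$ satisfies at most $s$ terms of the list. Hence at most $2^\lambda s$ terms are not rare at time $t$. All other terms vanish on $E_\tau$.

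It remains to count the transcripts. Let $T^*=T_1\cup\dots\cup T_t$, a set of at most $wn/\lambda$ literals. Every term contained in $T^*$ is satisfied by $x$. So for $j<t$, the term $T_{j+1}$ is the first one that is rare at time $j$ and contained in $T^*$, while for $j=t$ there is no such term. Thus $T^*$ determines $\tau$. The number of transcripts is at most $\sum_{i\le wn/\lambda}\binom ni2^i\le2^{\theta n}$.
\end{proof}

\subsection{Step 3: Constructing the Approximating Polynomial}

\begin{proof}[Proof of Theorem~\ref{thm:sparsify}]
We have $\theta\to0$ as $\lambda\to\infty$. By Fact~\ref{fact:cnf}, we can choose $\lambda=\lambda(w,\eps)$ so that, for all large $n$, every $w$-CNF on $n$ variables is approximated to error $2^{-\theta n-5}$ in degree at most $\eps n/2$. Set $W=20\cdot2^\lambda\sigma^{-w}$, so that $2^\lambda s=Wm$. Among all tuples of $m$ $w$-DNFs with at most $Wm$ terms in total, let $g_1',\dots,g_m'$ maximize $D=\adeg(F')$.

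Fix $S$, $\alpha$, and $E\in\mathcal E_{S,\alpha}$. Delete from $g_1^{S,\alpha},\dots,g_m^{S,\alpha}$ the terms that vanish on $E$, and substitute the resulting DNFs into $\Phi$. This gives a total function of approximate degree at most $D$. It agrees with $F$ on every input in $E$ that extends $\alpha$. Let $q_{S,\alpha,E}$ be its approximation from Fact~\ref{fact:error}. Let $\pi_E$ approximate the indicator of $E$ to error $2^{-\theta n-5}$, in degree at most $\eps n/2$. Define
\[p_S(x)=\sum_{\alpha\in\zo^S}\mathbf 1[x|_S=\alpha]\sum_{E\in\mathcal E_{S,\alpha}}\pi_E(x)\,q_{S,\alpha,E}(x)\]
if $|S|\le\eps n/2$, and $p_S=0$ otherwise. Then $\deg p_S\le\eps n+C_0D$.

Fix $x$. Replacing each $\pi_E$ by the exact indicator of $E$ changes $p_S(x)$ by at most $1/32$. Since the sets $E$ are disjoint, the new value lies in $[0,1]$. It is within $1/20$ of $F(x)$ whenever $|S|\le\eps n/2$ and $x\in V_{S,x|_S}$. Choose $S$ as in Lemma~\ref{lem:fragments}. The first condition fails with probability at most $1/20$ by Markov's inequality, and the second fails with probability at most $1/20$ by that lemma. Hence $\E_S\,p_S$ approximates $F$ to error $1/32+1/20+1/10<1/3$.
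\end{proof}

\subsection{Proof of Theorem~\ref{thm:magnify}}

We start from the formula of Theorem~\ref{thm:lower}, whose approximate degree is short of linear by a small power of $n$. We close this gap by masking its input once for every scale of $|I|$, and we hide the keys behind small copies of the assumed hard function. Sparse matrices are used scale by scale in a similar way in the encoding circuits of G\'al et al.~\cite{ghkpv}.

\begin{lemma}\label{lem:detector}
Let $\mathcal I$ be a nonempty family of subsets of $[N]$, each of size at least $s\ge1$. If $M\ge32\ln(4|\mathcal I|)$, then there is a matrix $A\in\F_2^{N\times M}$ with $O(M/s+\log N)$ ones in each row such that $|\partial_AI|\ge M/8$ for all $I\in\mathcal I$.
\end{lemma}

\begin{proof}
Make each entry $1$ independently with probability $1/(2s)$. For $I\in\mathcal I$, each column belongs to $\partial_AI$ independently with probability $\frac12(1-(1-1/s)^{|I|})>\frac14$. By the Chernoff bound, $|\partial_AI|<M/8$ with probability at most $e^{-M/32}\le1/(4|\mathcal I|)$. By the Chernoff bound again, all rows have the stated weight with probability at least $3/4$.
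\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:magnify}]
Let $h_b\colon\zo^b\to\zo$ be an AC$^0$ family with $\adeg(h_b)=\Omega(b)$. It has constant-depth formulas of size $b^{O(1)}$. Let $n$ be large, let $N=\lfloor n/\log^4n\rfloor$, and let $\gamma>0$ be a small constant.

\paragraph{Hiding a bit.}
Given an integer $r\ge1$, choose $b=O(r)$ with $\adeg(h_b)\ge r$. By linear programming duality (see~\cite{patmat}), there are distributions $\mu_0,\mu_1$ on $\zo^b$ that give the same expectation to every polynomial of degree less than $r$, and satisfy $\E_{\mu_1}h_b-\E_{\mu_0}h_b>2/3$. The \emph{$r$-encoding} of a bit $\xi$ consists of $O(\log N)$ independent samples from $\mu_\xi$. A monomial of degree less than $r$ has the same expectation under the encodings of $0$ and $1$. The majority of the values of $h_b$ on the samples recovers $\xi$ except with probability $N^{-2}$.

\paragraph{Reaching nearly linear degree.}
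By Theorem~\ref{thm:lower}, there is a constant-depth formula $f$ on $N$ variables of size at most $N^2$ with $d:=\adeg(f)=\Omega(N^{1-\gamma})$. Consider the scales $s=d,2d,4d,\dots$ up to $N$. For each scale, apply Lemma~\ref{lem:detector} to the sets $I$ with $s\le|I|<2s$. This gives a matrix $A_s$ with $O(s\log N)$ columns and $O(\log N)$ ones per row, such that $|\partial_{A_s}I|\ge s$ for all these $I$. Place the matrices $A_s$ side by side to form $A$.

Each column of $A_s$ indexes a key bit. Give that bit its own block of variables, large enough to hold an $\lceil N/s\rceil$-encoding. Let $\kappa(x)$ be the key decoded from these blocks, and define $g(u,x)=f(u\oplus A\kappa(x))$. Each scale uses $O(N\log^2N)$ variables, so $g$ has $O(N\log^3N)=o(n)$ variables.

Let $p$ be the polynomial that Fact~\ref{fact:error} provides for $g$, and let $t$ be its degree. Let $Q(u,\kappa)$ be the expectation of $p(u,x)$ when the blocks of $x$ independently encode the bits of $\kappa$. There are $O(N\log N)$ key bits, so $Q$ approximates $f(u\oplus A\kappa)$ to error $1/20+o(1)$. The expectation of a monomial of $p$ depends on at most $ts/N$ key bits of scale $s$. Hence, whenever $\hat Q(I,S)\ne0$, the set $S$ contains at most $ts/N$ such bits. Lemma~\ref{lem:mask} gives a set $I$ with $|I|\ge d$ and $\hat Q(I,\partial_AI)\ne0$. At the scale with $s\le|I|<2s$, we get $s\le ts/N$. So $t\ge N$, and $\adeg(g)\ge N/C_0$.

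\paragraph{Removing the logarithms.}
View $g$ as a function of $N'=\lfloor n/65\rfloor$ variables. Apply Lemma~\ref{lem:detector} with $M=64N'$ to all subsets of $[N']$ of size at least $N/C_0$. This gives a matrix $A'$ with $O(\log^4n)$ ones per row. The function $g(u'\oplus A'\kappa')$ has at most $n$ variables. By Lemma~\ref{lem:mask}, its approximate degree is at least $M/8=\Omega(n)$.

Parities of $O(\log^4n)$ bits and majorities of $O(\log n)$ bits have constant-depth formulas of size $n^{o(1)}$. Each copy of $h_b$ has $b=O(N^\gamma)$. So the final function has a constant-depth formula of size $n^{2+O(\gamma)}$, and it remains to take $\gamma$ small.
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Linear Approximate Degree with Linearly Many Wires}

The constants in Theorem~\ref{thm:general} do not depend on $k$, so we may let $k$ grow with $n$.

\begin{corollary}
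There are monotone circuits on $n$ variables with $O(n)$ wires, depth $O(\log\log n)$, and approximate degree $\Omega(n)$. Conversely, circuits with $O(n)$ wires and approximate degree $\Omega(n)$ must have depth $\Omega(\log\log n)$.
\end{corollary}

\begin{proof}
For large $n$, apply Theorem~\ref{thm:general} with $k=\lceil\log_{5/4}\log_2n\rceil$ and $m=\lfloor n/22^k\rfloor$. Then $n/2\le N_k\le n$ and $m^{\beta_k}\le2$. For the converse, Proposition~\ref{prop:wires} in the appendix shows that the depth $\ell$ satisfies $n^{2^{-\ell}}=O(\log^2n)$.
\end{proof}

\subsection{Quantum Communication Complexity of Small Formulas}

\begin{corollary}
Fix $0<\delta\le1/2$, and let $1\le L\le n^{2-\delta}$. There is a constant-depth formula $F\colon\zo^{4n}\times\zo^{4n}\to\zo$ of size $O(L)$ whose bounded-error quantum communication complexity is $\Omega_\delta(\sqrt L)-O(1)$, even with shared entanglement.
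\end{corollary}

\begin{proof}
Take $f$ from Theorem~\ref{thm:lower}, and replace its $i$th input by $\bigvee_{j=1}^4(x_{i,j}\wedge y_{i,j})$. The size grows by a factor of $8$. The pattern matrix method~\cite{patmat} shows that the resulting function needs $\Omega(\adeg(f))-O(1)$ qubits of communication.
\end{proof}

Simulating Reichardt's algorithm as in~\cite{bcw} gives a protocol of cost $O(\sqrt L\log n)$ for every formula of size $L$. So the corollary is tight up to a logarithmic factor.

\subsection{The Approximate Degree of $K$-Sum}

Let $R$ be the least power of two that exceeds $n$. The function $\SUM_{K,n}$ takes $n$ integers modulo $R^{2K}$, written in binary, and asks whether the entries in some $K$ distinct positions sum to zero. For constant $K$, it is a DNF of polynomial size. Its quantum query complexity has exponent $K/(K+1)$~\cite{ambainis,bs}. We know of no published lower bound on its approximate degree with exponent above $3/4$.

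\begin{theorem}
There is an absolute constant $C_1$ such that $\adeg(\SUM_{K,n})=\Omega_K\bigl(n^{1-C_1K^{-1/9}}\bigr)$ for every fixed $K\ge2$.
\end{theorem}

\begin{proof}
Let $k$ be the largest integer such that the complete $6$-ary tree of depth $k$ has at most $K$ nodes. Then $6^k>K/8$. Since $\log_6(5/4)>1/9$, we have $\beta_k=O(K^{-1/9})$. Take the functions $f_0,\dots,f_k$ from the proof of Theorem~\ref{thm:general}, with the largest $m$ such that $32KN_k\le n$. Then $\adeg(f_k)=\Omega_K(n^{1-\beta_k/2})$. We reduce $f_k$ to $\SUM_{K,n}$.

For each $j\ge1$, partition the variables of $f_j$ into \emph{groups}. The groups are the blocks of Section~\ref{sec:construction}, together with a singleton for each remaining variable. Number the groups by integers in $[N_k]$.

A \emph{label} for a tree node at depth $j<k$ consists of a variable of $f_j$ and one of the $32$ conjunctions in Equation~\eqref{eq:Y} for that variable. The conjunction names six groups of variables of $f_{j+1}$, and we say that it \emph{requests} these groups from the six children, in order. A label for a leaf is a variable of $f_k$. By~\eqref{eq:Y}, $f_k(x)=1$ if and only if the tree has a labeling in which every child's variable lies in the requested group and every leaf's variable equals $1$ in $x$. Add isolated nodes, each with one possible label, so that there are exactly $K$ nodes.

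For each node $\nu$ and each of its labels, form an integer vector with the following coordinates.
\begin{itemize}
\item One coordinate for each node. It equals $K-1$ at $\nu$ and $-1$ elsewhere.
\item One coordinate for each edge. If $\nu$ is the parent on that edge, it is the number of the requested group. If $\nu$ is the child, it is minus the number of the group containing $\nu$'s variable. Otherwise it is $0$.
\item One last coordinate. It equals $1-x_i$ if $\nu$ is a leaf of the tree labeled by variable $i$, and $0$ otherwise.
\end{itemize}
This gives at most $n$ vectors. Pad the list to length $n$ with vectors that are $1$ in the last coordinate and $0$ elsewhere.

A sum of $K$ vectors vanishes in the last coordinate exactly when it uses no padding and no leaf whose variable is $0$. In that case it vanishes in the node coordinates exactly when it uses each node once. The edge coordinates then check the requests. So some $K$ of the vectors sum to zero if and only if $f_k(x)=1$.

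Encode a vector $(e_0,e_1,\dots)$ as $\sum_ie_iR^i$ modulo $R^{2K}$. There are at most $2K$ coordinates. For large $n$, every coordinate of a sum of $K$ vectors has absolute value less than $R$. Hence such a sum is zero if and only if its encoding is zero. Each bit of the resulting instance depends on at most one bit of $x$. Therefore $\adeg(\SUM_{K,n})\ge\adeg(f_k)$.
\end{proof}

\section{Future Directions}\label{sec:future}

\subsection{Closing the Gap Around Quadratic Size}
Problem~\ref{prob:linear} remains open. By Theorems~\ref{thm:upper} and~\ref{thm:magnify}, it is decided by formulas of size between $\omega(n^2)$ and $n^{2+\delta}$. We also do not know whether a single AC$^0$ family has approximate degree $n^{1-o(1)}$.

The saving in Theorem~\ref{thm:upper} is very small, because the sequence $w_j$ grows like a tower. It is natural to ask whether constant-depth formulas have approximate degree $o(\sqrt L)$ for every $L=n^{2-o(1)}$. A positive answer would show that the range of $L$ in Theorem~\ref{thm:lower} is exactly right.

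\subsection{An Explicit Construction}
The only non-explicit ingredient of Theorem~\ref{thm:lower} is Lemma~\ref{lem:expander}. Explicit unique-neighbor expanders with constant left degree and a comparable polynomial imbalance would make the formulas explicit.

\appendix

\section{An Upper Bound in Terms of Wires}

The following variant of the bound of Bun, Kothari, and Thaler~\cite{bkt19} counts wires rather than gates, and is uniform in the depth.

\begin{proposition}\label{prop:wires}
A circuit of depth $\ell$ with $s\ge2$ wires has approximate degree $O(s^{1-2^{-\ell}}\log^2s)$, where the implied constant is absolute.
\end{proposition}

\begin{proof}
Let $q_\ell$ be the largest bounded-error quantum query complexity of a circuit of depth at most $\ell$ with at most $s$ wires. Then $q_0=1$ and $1\le q_\ell\le s$. By~\cite{beals}, it suffices to bound $q_\ell$.

Call a gate a \emph{bottom gate} if all of its inputs are literals. Grover search evaluates a bottom gate of fan-in $r$ to error $1/\mathrm{poly}(s)$ with $O(\sqrt r\log s)$ queries. Let $b=s/q_{\ell-1}$. First evaluate all bottom gates of fan-in greater than $b$. This takes $O((s/\sqrt b)\log s)$ queries in total. Then run the algorithm for the circuit of depth $\ell-1$ above the bottom gates, and evaluate the remaining bottom gates on demand. This takes $O(q_{\ell-1}\sqrt b\log s)$ queries.

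Hence $q_\ell\le C'\sqrt{s\,q_{\ell-1}}\,\log s$ for an absolute constant $C'\ge1$. Induction gives $q_\ell\le(C'\log s)^2\,s^{1-2^{-\ell}}$.
\end{proof}

\end{document}
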